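# The rank zero Bloch–Kato conjecture for conjugate-symplectic motives at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a modular elliptic curve without complex multiplication over a totally real field, and let $F$ be any CM quadratic extension of that field. We prove that if $L(r,\mathrm{Sym}^{2r-1}A_F)\neq0$, then the corresponding Bloch–Kato Selmer group vanishes for every prime $\ell$. This follows from a theorem on conjugate self-dual automorphic representations of $\mathrm{GL}_{2r}$ of any balanced weight, with no hypothesis on the residual representation or on ramification at $\ell$.

## 1. Introduction

Let $F$ be a CM field with maximal totally real subfield $F^+$ and complex conjugation $c$. Put $n=2r$. Call a cuspidal representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_F)$ *balanced* if $\Pi^\vee\cong\Pi^c$ and its parameter at each archimedean place is $\bigoplus_i(z/\bar z)^{m_i}$, with
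$$m_i\in\tfrac12+\mathbb Z,\qquad m_1>\dots>m_r>0>m_{r+1}>\dots>m_n .$$
It has *minimal weight* if always $m_i=r+\frac12-i$.

Fix a prime $\ell$ and identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$. Let $\varepsilon$ be the cyclotomic character. Put $V=\rho_\Pi(r)$, so that $V^c\cong V^\vee(1)$. The Bloch–Kato conjecture predicts that $L(\frac12,\Pi)\ne0$ implies $H^1_f(F,V)=0$.

### Previous results

For general $r$, the best results I know are those of Peng [Pe], which build on Liu–Tian–Xiao–Zhang–Zhu [LTXZZ]. They concern minimal weight and need $F^+\neq\mathbb Q$ when $r>1$. Peng proves the implication:

- for $\mathrm{Sym}^{2r-1}A_F$ and all but finitely many $\ell$ (Theorem A);
- for general $\Pi$ at "admissible" primes (Theorem B);
- for all but finitely many $\ell$, if $\Pi$ is supercuspidal at one place and Steinberg at a good inert place (Theorem C).

Admissibility consists of seven conditions. They include $\ell\geq4r+2$, no ramification at $\ell$, residual irreducibility and rigidity. The proofs also use a description of the cohomology of unitary Shimura varieties, which [Pe] takes from announced work.

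Corato-Zanarella [CZ] treats representations with a unitary Friedberg–Jacquet period, again at admissible primes. Sweeting [Sw] treats $\mathrm{GSp}_4/\mathbb Q$ under residual hypotheses. For $r=1$, Nekovář [Ne] proved results with no residual hypothesis.

### New results

**Theorem 1.1.** *Let $F$ be any CM field, $\Pi$ balanced, and $\ell$ any prime. Assume that $V$ is irreducible and $L(\frac12,\Pi)\neq0$. Let $V^+$ be an irreducible constituent of $\mathrm{Ind}_F^{F^+}V$ satisfying:*

**(H)** *There is $\gamma\in G_{F^+}\smallsetminus G_F$ such that $1$ is a simple root of the characteristic polynomial of $\gamma^2$ on $V$, and $1$ is an eigenvalue of $\gamma$ on $V^+$.*

*Then $H^1_f(F^+,V^+)=0$. In particular, if* (H) *holds for each constituent, then $H^1_f(F,V)=0$.*

If $\Pi\not\cong\Pi^\vee$, there is one constituent and the last clause of (H) is automatic. The hypotheses then follow from just two of Peng's conditions, $(\Lambda3)$ and $(\Lambda4\text{-}2)$: take the prime-to-$\ell$ part of his Galois element. If $\Pi\cong\Pi^\vee$, there are two constituents. We then ask for an element for each, whereas [Pe] asks for one.

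**Corollary 1.2.** *Let $A/F^+$ be a modular elliptic curve without complex multiplication over $\overline F$. Let $\chi$ be a finite order Hecke character of $F$, trivial on $\mathbb A_{F^+}^\times$. If $L(r,\mathrm{Sym}^{2r-1}A_F\otimes\chi)\neq0$, then*
$$H^1_f\big(F,\mathrm{Sym}^{2r-1}H^1(A_{\overline F},\mathbb Q_\ell)(r)\otimes\chi\big)=0\quad\text{for every prime }\ell .$$
*The same holds for the central twists of the odd symmetric powers of a non-CM Hilbert newform over $F^+$ of even parallel weight, trivial character and rational Hecke eigenvalues.*

Taking $\chi=1$ gives Peng's Theorem A with no exceptional primes and with $F^+=\mathbb Q$ allowed.

**Corollary 1.3.** *Let $\Pi\not\cong\Pi^\vee$ be balanced and Steinberg at an inert place $v$. If $L(\frac12,\Pi)\ne0$, then $H^1_f(F,V)=0$ for every $\ell$ not below $v$.*

### Method

We construct ramified classes by level raising, following Bertolini–Darmon [BD] and [LTXZZ]. As in [Ne] and [Sw], we allow errors that are bounded independently of the auxiliary prime.

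The main new step replaces the deformation theory used in [LTXZZ], [Pe] and [Sw]. We realize the ramified Shimura variety as a special divisor in one with good reduction. A supersingular cycle then has two cohomology classes, one from each space. Both are integral Hecke eigenvectors, and their ratio is essentially the level raising factor. A linking pairing turns this into the required congruence.

We also borrow the following ideas:

- the Burger–Sarnak argument for Fourier–Jacobi periods, from [Pe];
- the change of test function and the use of isotypic Galois modules, from [Sw];
- the use of a second intersection matrix, from [LTXZZ];
- the use of affine strata to control torsion, from Boyer [Bo].

### Standing inputs

Besides the results cited where they are needed, we use two throughout.

**(A)** *The endoscopic classification for unitary groups* [Mo], [KMSW]. Every discrete automorphic representation has a global parameter. The representations whose parameter is a given cuspidal $\Pi'$ are exactly the members of the global packet of $\Pi'$, each with multiplicity one. Local packets are compatible with tempered parabolic induction. As in [Pe] and [LTXZZ], we take this classification as known; its proof uses the twisted weighted fundamental lemma.

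**(B)** *Galois representations* [CH], [Ca]. A regular algebraic conjugate self-dual cuspidal representation is tempered. Its Galois representation satisfies local–global compatibility, and is pure, at every finite place, including those above $\ell$.

## 2. A Satake transform

Consider a split hermitian space of dimension $2r$ over $\mathbb Q_{p^2}$. For self-dual lattices $\Lambda'\subset p^{-1}\Lambda$, put $k(\Lambda,\Lambda')=r-\mathrm{length}\big((\Lambda+\Lambda')/\Lambda\big)$. A sequence $s=(s_k)$ defines a spherical Hecke operator
$$\mathcal T[s]:\Lambda\mapsto\sum_{\Lambda'}s_{k(\Lambda,\Lambda')}\Lambda'.$$
We need the three sequences
$$a_k=\prod_{i=1}^k(p^{2i-1}+1),\qquad b_k=(-p)^ka_k,\qquad e_k=\sum_{j=0}^kb_j\prod_{i=j+1}^k(1-p^{2i}).$$
Here $a_k$ is the number of maximal isotropic subspaces in a hermitian space of dimension $2k$ over $\mathbb F_{p^2}$.

Write the base change Satake parameter of an unramified representation as $\{\nu_i^{\pm1}\}_{1\le i\le r}$. Put $y_i=\nu_i+\nu_i^{-1}$ and $y_0=p+p^{-1}$. The next identities are essentially those of [LTXZZ, Appendix B].

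**Lemma 2.1.** *The eigenvalues of $\mathcal T[a]$, $\mathcal T[b]$ and $\mathcal T[e]$ are $p^{r^2}$ times*
$$\prod_i(y_i+2),\qquad \prod_i(y_i-y_0),\qquad \prod_i(y_i-y_0)+(p^{-1}-p)\sum_j\prod_{i\neq j}(y_i-y_0),$$
*respectively, with indices running from $1$ to $r$.*

*Proof.* Split off a hyperbolic plane, $\Lambda=\langle v_+\rangle\oplus\Lambda_0\oplus\langle v_-\rangle$. Each $\Lambda'$ is the image of some $\langle p^{-m}v_+\rangle\oplus\Lambda_0'\oplus\langle p^mv_-\rangle$ under a unipotent element $v_-\mapsto v_-+v+zv_+$. Fix $\Lambda_0'$, and put $k=k(\Lambda_0,\Lambda_0')$ and $i=r-1-k$.

For $m=1$ there is one $\Lambda'$, and for $m=-1$ there are $p^{4r-2}$. All these have invariant $k$.

For $m=0$, the class of $v$ must be isotropic in the $2k$-dimensional space $p^{-1}(\Lambda_0\cap\Lambda_0')/(\Lambda_0+\Lambda_0')$. The zero class gives $p^{2i}$ lattices of invariant $k+1$ and $(p-1)p^{2i}$ of invariant $k$. Each of the $(p^{2k}-1)(p^{2k-1}+1)$ other classes gives $p^{2i+1}$ lattices of invariant $k-1$.

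So the constant term of $\mathcal T[s]$ is $p^{2r-1}\mathcal T[(y_1+\mathcal D)s]$, where
$$(\mathcal Ds)_k=p^{-2k-1}\big(s_{k+1}+(p-1)s_k+p(p^{2k}-1)(p^{2k-1}+1)s_{k-1}\big).$$
By induction, the eigenvalue is $p^{r^2}\big(\prod_i(y_i+\mathcal D)s\big)_0$. Substitution, using $e_k=(1-p^{2k})e_{k-1}+b_k$, gives
$$\mathcal Da=2a,\qquad \mathcal Db=-y_0b,\qquad \mathcal De=-y_0e+(p^{-1}-p)b.$$
The formulas follow. ∎

## 3. Theta series

Assume the hypotheses of Theorem 1.1 from now on.

### 3.1. A definite unitary group

Let $G=\mathrm U(r,r)$ be the quasi-split unitary group over $F^+$. By (A), there is a cuspidal representation $\sigma$ of $G$ with parameter $\Pi$ and holomorphic discrete series at infinity. Since $\Pi$ is balanced, these discrete series are theta lifts from the compact group $\mathrm U(n)$.

Because $L(\frac12,\Pi)\neq0$, theta dichotomy and the Rallis inner product formula ([Li, §2], [Ya, §10]) give a totally positive definite hermitian space $W$ of dimension $n$ to which $\sigma$ lifts nontrivially. So $\sigma$ is the theta lift of an automorphic representation $\pi$ of $J=\mathrm U(W)$, with parameter $\Pi$ or $\Pi^\vee$. The lift of $\pi$ is cuspidal by the tower property, since $\pi$ is tempered.

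Fix $f_0\in\pi$ and a polynomial times the Gaussian, $\phi_\infty$, with the following property: the map $\phi\mapsto\theta(f_0,\phi_\infty\otimes\phi)$ sends $\mathcal S(W^r\otimes\mathbb A_f)$ onto $v_\infty\otimes\sigma_f$, where $v_\infty$ lies in the lowest $K$-type.

Let $W^\sharp=W\oplus Fu$, with $(u,u)$ totally positive. Fix a splitting character for the line $Fu$. Let $\omega_u$ be its Weil representation, and $\theta_u$ its theta series with the Gaussian at infinity. The products $\theta\cdot\theta_u$ define a $G(\mathbb A_f)$-equivariant map
$$\Theta:\mathcal S\big((W^\sharp)^r\otimes\mathbb A_f\big)\longrightarrow\{\text{holomorphic cusp forms on }G\}.$$
Their weight is again that of a holomorphic discrete series.

**Proposition 3.1.** *For a suitable choice of $(u,u)$, the image of $\Theta$ contains the finite part of a cuspidal representation $\sigma_1$ with cuspidal parameter $\Pi_1$. Moreover, $\gamma$ in* (H) *can be chosen so that, with $V_1=\rho_{\Pi_1}(r)$,*
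$$\det\big(\varepsilon(\gamma)+\gamma^2\mid V_1\big)\neq0.\tag{1}$$

*Proof. Step 1: two auxiliary places.* Let $\gamma_0$ satisfy (H). Let $\mathcal G$ be the image of $G_{F^+}$ under $\mathrm{Ind}V\oplus\varepsilon$. Choose an open pro-$\ell$ subgroup $\mathcal G_1$ of the image of $G_F$, and an integer $m$ with $\ell^m\geq2n$. The $\ell^m$-th powers in $\mathcal G_1$ contain an open normal subgroup $\mathcal G_2$ of $\mathcal G$.

Choose a prime $\mathfrak q\nmid2\ell$ of $F^+$, unramified for $F$ and $\sigma$, with a Frobenius element in $\gamma_0\mathcal G_2$. It is inert in $F$. Also choose a split prime $\mathfrak q'$.

Let $\tau$ be the principal series of $G(F^+_{\mathfrak q})$ induced from unitary characters $\chi_1,\dots,\chi_r$ of $F_{\mathfrak q}^\times$. We require the restrictions of the $\chi_i^{\pm1}$ to the units of $F^+_{\mathfrak q}$ to be distinct, of orders greater than $n$ and prime to $\ell$. Then $\tau$ is irreducible and is the only member of its Vogan packet. Let $\tau'$ be a unitary supercuspidal representation of $G(F^+_{\mathfrak q'})\cong\mathrm{GL}_n(F^+_{\mathfrak q'})$.

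*Step 2: local nonvanishing.* By the Fourier–Jacobi case of the local Gan–Gross–Prasad conjecture [GI], $\tau$ is a quotient of $\sigma'\otimes\omega_{u,\mathfrak q}$ for some $\sigma'$ in the packet of $\sigma_{\mathfrak q}$. Conjugation by similitudes permutes this unramified packet transitively, fixes $\tau$, and rescales $(u,u)$. So we can choose $(u,u)$ to make $\sigma'=\sigma_{\mathfrak q}$.

At $\mathfrak q'$, Rankin–Selberg integrals show that $\tau'$ is a quotient of $\sigma_{\mathfrak q'}\otimes\omega_{u,\mathfrak q'}$. Put $\mathcal Q=\{\mathfrak q,\mathfrak q'\}$. Then $(\sigma\otimes\omega_u)_{\mathcal Q}$ has a nonzero summand in the Bernstein component of $\tau\otimes\tau'$.

*Step 3: globalization.* Tensoring with a vector away from $\mathcal Q$ and evaluating at the identity defines functionals on $\sigma_{\mathcal Q}$. They separate points, by weak approximation.

The analogous functionals on $\omega_{u,\mathcal Q}$ also separate points. Indeed, choose $x\in F^r$ at which a given Schwartz function is nonzero, and shrink the support away from $\mathcal Q$ until the term $x$ dominates the theta series.

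Hence the products of these functionals separate the points of $(\sigma\otimes\omega_u)_{\mathcal Q}$. It follows that the image of $\Theta$, which is semisimple, contains some $\sigma_{1,f}$ in the chosen Bernstein component. It is supercuspidal at $\mathfrak q'$, so its parameter $\Pi_1$ is cuspidal. At $\mathfrak q$ it is induced from unramified twists $\chi_i'$ of the $\chi_i$.

*Step 4: the Galois element.* For a Frobenius lift $\varphi\in G_{F^+_{\mathfrak q}}$, the eigenvalues of $\varphi^2$ on $V_1$ are $\varepsilon(\varphi)\chi_i'(x)^{\pm1}$. As $\varphi$ varies, $x$ runs through a coset of the units of $F^+_{\mathfrak q}$. Each eigenvalue is congruent to $-\varepsilon(\varphi)$ for a proportion less than $1/n$ of these $x$. So we can choose $\varphi$ with $\det(\varepsilon(\varphi)+\varphi^2\mid V_1)$ an $\ell$-adic unit.

Choose $g\in G_F$, topologically generating a pro-$\ell$ group, such that $\gamma=\varphi g^{\ell^m}$ has the same image in $\mathcal G$ as $\gamma_0$. The element $g^{\ell^m}$ acts trivially on the reductions of $\varepsilon$ and of any stable lattice in $\mathrm{Ind}V_1$. So $\gamma$ satisfies (H) and (1). ∎

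### 3.2. Fourier coefficients

Integrate $f_0$ against the polynomial part of $\phi_\infty$ over $J(F^+\otimes\mathbb R)$. This gives a function $f$ on $J(\mathbb A_f)$ whose values are polynomials of bounded degree on the $\mathbb Q$-vector space $W^r$. It satisfies $f(gh)(gx)=f(h)(x)$ for $g\in J(F^+)$.

Let $K$ be a small neat level and $S=J(F^+)\backslash J(\mathbb A_f)/K$. Up to a nonzero factor independent of $\phi$, the $T$-th Fourier coefficient of $\Theta(\phi)$ at the identity is
$$\mathsf a_f(T,\phi)=\sum_{h\in S}\ \sum_{x\in(W^\sharp)^r,\ (x,x)=T}f(h)(\mathrm{pr}_Wx)\,\phi(h^{-1}x).$$
By real approximation and cuspidality, we can fix $T_0>0$ and a $\overline{\mathbb Z}_\ell$-valued $\phi_0$ with $\Theta(\phi_0)\in\sigma_1$ and $\mathsf a_f(T_0,\phi_0)\neq0$.

We fix the following further data.

- A lattice $\Lambda^\sharp\subset W^\sharp$, which is the sum of a lattice $\Lambda\subset W$ and a lattice in $Fu$, such that $\phi_0$ is supported on $(\Lambda^\sharp\otimes\widehat{\mathbb Z})^r$.
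- A small neat level $K^\sharp$ for $\mathrm U(W^\sharp)$ fixing $\Lambda^\sharp$ and $\phi_0$. We take $K=K^\sharp\cap J(\mathbb A_f)$.
- A finite set $\Sigma\ni2,\ell$ of rational primes outside which all data are unramified. In particular, outside $\Sigma$ the lattice $\Lambda^\sharp$ is self-dual, $K^\sharp$ is its stabilizer, and $\phi_0$ is the characteristic function of $(\Lambda^\sharp)^r$.
- A large finite extension $E/\mathbb Q_\ell$, with ring of integers $O$.

Let $\mathcal L$ be the module of polynomials of the given bounded degree on $\Lambda_\ell^r$, with coefficients in $O$. It defines a local system on $S$. After scaling, $f$ is an element of $M=H^0(S,\mathcal L)$, via $h\mapsto f(h)(h_\ell\,\cdot)$. In minimal weight, $\mathcal L=O$.

### 3.3. The auxiliary primes

Let $\gamma$ be any element satisfying (H) and (1). By Chebotarev's theorem, choose a sequence of distinct degree one primes $\mathfrak p$ of $F^+$, with Frobenius elements tending to $\gamma$ in the Galois group of the maximal extension unramified outside $\Sigma$. They are inert in $F$.

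Let $p$ be the norm of $\mathfrak p$, and let $\mathrm{Fr}\in G_{F_{\mathfrak p}}$ be the square of the chosen Frobenius element. Then $p\to\xi:=\varepsilon(\gamma)$ and $\mathrm{Fr}\to\gamma^2$.

We write $x\asymp1$ if $|x|_\ell$ is bounded above and below by positive constants along the sequence. We discard finitely many $\mathfrak p$ whenever necessary.

Let $\alpha$ be the eigenvalue of $\mathcal T[a]$ on $\sigma_{1,\mathfrak p}$. Let $\beta$ and $\eta$ be those of $\mathcal T[b]$ and $\mathcal T[e]$ on $\pi_{\mathfrak p}$.

The characteristic polynomial of $\mathrm{Fr}$ on $V$ is $\prod_i(\lambda^2-py_i\lambda+p^2)$, and its limit has the simple root $1$. Hence $\xi^2\ne1$, the root $\xi^2$ is also simple, and exactly one of the limiting $y_i$ equals $\xi+\xi^{-1}$. Lemma 2.1, formula (1) and temperedness now give
$$p+1\asymp1,\qquad\alpha\asymp1,\qquad\eta\asymp1,\qquad\beta\neq0,\qquad\beta\to0.\tag{2}$$

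Define a function $\Phi$ on $(W^\sharp_{\mathfrak p})^r$ as follows. It is supported on those $x\in(p^{-1}\Lambda^\sharp_{\mathfrak p})^r$ for which $p\,(x,x)$ is integral. If the components of such an $x$ span a subspace of dimension $r-k$ modulo $\Lambda^\sharp_{\mathfrak p}$, then
$$\Phi(x)=\prod_{i=1}^k(1-p^{2i}).$$

**Proposition 3.2.** *For each $\mathfrak p$ there are $T>0$, an element $f'\in M$ with the same Hecke eigenvalues as $f$, and a $K^\sharp$-invariant characteristic function $\phi'$ away from $\mathfrak p$, such that*
$$\mathsf a_{f'}(T,\Phi\otimes\phi')\asymp1 .$$
*We may take $\phi'$ to be standard at the other primes above $p$, and supported on $(\Lambda^\sharp_\ell)^r$ at $\ell$.*

*Proof.* Let $K^\circ\subset G(\mathbb Q_p)$ be the standard hyperspecial subgroup. Let $K^\bullet$ be the hyperspecial subgroup with integral diagonal blocks, upper right block divisible by $p$, and lower left block with denominator $p$. Let $I$ and $I^\vee$ be the sums over $K^\bullet/(K^\circ\cap K^\bullet)$ and $K^\circ/(K^\circ\cap K^\bullet)$. By the counting interpretation of $a_k$, we have $I^\vee I=\mathcal T[a]$.

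Let $\mathbf 1$ be the characteristic function of $(\Lambda^\sharp_{\mathfrak p})^r$. We claim that
$$I(\mathbf 1)=(-1)^rp^{-r(r+1)}\Phi .$$
By the Bruhat decomposition, the cosets in $I$ are indexed by a subspace $\mathcal A\subset\mathbb F_{p^2}^r$, of codimension $j$ say, and a hermitian $j\times j$ matrix modulo $p$. The Weyl element sends $\mathbf 1$ to $(-1)^jp^{-(2r+1)j}$ times the characteristic function of those $x\in(p^{-1}\Lambda_{\mathfrak p}^\sharp)^r$ whose reduction kills $\mathcal A$. The sum over matrices multiplies this by $p^{j^2}$ if $p(x,x)$ is integral, and by $0$ otherwise.

Putting $m=r-j$, the value on the support of $\Phi$ is
$$(-1)^rp^{-r(r+1)}\sum_m(-1)^mp^{m(m+1)}\binom km_{p^2}.$$
The $q$-binomial theorem proves the claim.

Since $\Theta(I^\vee I\phi_0)=\alpha\,\Theta(\phi_0)$, some $g\in K^\circ$ satisfies
$$|\mathsf a_f(T_0,g\Phi\otimes\phi_0^{\mathfrak p})|_\ell\geq|\alpha\,\mathsf a_f(T_0,\phi_0)|_\ell .$$
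By the Iwasawa decomposition relative to $K^\bullet$, we may take $g$ in the Siegel parabolic instead. On the set $(x,x)=T_0$, the function $g\Phi$ is then an $\ell$-adic unit times $\Phi(xg_1)$, for some $g_1\in\mathrm{GL}_r(F_{\mathfrak p})$.

By weak approximation, take $g_1\in\mathrm{GL}_r(F)$, integral and invertible at all other places above $p\ell$. Substitute $x\mapsto xg_1^{-1}$. This changes $T_0$ to some $T>0$ and $f$ to some $f'\in M$. It changes $\phi_0^{\mathfrak p}$ to a $\overline{\mathbb Z}_\ell$-combination of characteristic functions of the stated kind. One of them satisfies the same lower bound, and $\alpha\asymp1$. ∎

## 4. Cohomology of the ramified Shimura variety

Choose a totally positive $\varpi\in F^+$ of valuation $1$ at $\mathfrak p$ and $0$ at the other primes above $p$. Let $W'$ be the hermitian space with signature $(n-1,1)$ at one real place, positive definite at the others, and isometric to $(W,\varpi(\,,))$ at all finite places except $\mathfrak p$. It is nonsplit at $\mathfrak p$.

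Put $W'^\sharp=W'\oplus Fu$, where $u$ now has length $\varpi(u,u)$. Choose a self-dual lattice in $W'^\sharp_{\mathfrak p}$ containing $u$. Its stabilizer $K_1'$ in $\mathrm U(W'_{\mathfrak p})$ has index $p+1$ in a special maximal compact subgroup $K'$. The group $K'$ is generated by $K_1'$ and the centre.

Let $X\to Y$ be the Shimura varieties over $F$ of $\mathrm U(W')$ and $\mathrm U(W'^\sharp)$. Their levels are $K$ and $K^\sharp$ away from $\mathfrak p$, and the stabilizers of this lattice at $\mathfrak p$. Thus $\dim X=d:=2r-1$. The module $\mathcal L$ defines a local system on $X$.

Let $\mathbb T$ be the tensor product of the spherical Hecke $O$-algebras of $J$ at the split degree one primes not above $\Sigma\cup\{p\}$. Write $t\mapsto t^*$ for transposition. For a corresponding prime $w$ of $F$, of norm $q$, put
$$P_w(\lambda)=\sum_i(-1)^iq^{i(i-1)/2}T_{w,i}\lambda^{n-i}.$$
We use the Eichler–Shimura relation for Shimura varieties of abelian type [DHKZ, §1.4]. It says that $P_w(\mathrm{Frob}_w)=0$ on cohomology with coefficients in $O/\ell^m$, at any sufficiently small level that is hyperspecial at $q$. We normalize the $T_{w,i}$ so that $\mathrm{Frob}_w$ is geometric Frobenius.

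For a cohomological eigensystem $\mathfrak a$ of $\mathbb T$, (A) and (B) give a semisimple Galois representation with Frobenius polynomials $\mathfrak a(P_w)$. Let $V_{\mathfrak a}$ be its $r$-th Tate twist.

Let $\mathfrak f$ be the eigensystem of $f$, and write $t(V)=\mathfrak f(t^*)$. The representation attached to $t\mapsto t(V)$ is $V$ or $V^c$. Theorem 1.1 and the conclusions of §3 are symmetric in these two, so we assume it is $V$.

Fix a prime $q\notin\Sigma$ that splits completely in $F$, and a prime $w\mid q$. Let $R\in\mathbb T$ be the resultant of $P_w(\lambda)$ and $P_w(q\lambda)$. By temperedness, $\mathfrak f(R)$ and $\mathfrak f(R^*)$ are nonzero.

**Lemma 4.1.** *Let $\mathcal F$ be $\mathcal L/\ell^m$ or $\mathcal L^\vee/\ell^m$. Then $R^d$ kills $H^i(X_{\overline F},\mathcal F)$ for $i<d$. Moreover, $R^dP_{w'}(\mathrm{Frob}_{w'})$ kills $H^d(X_{\overline F},\mathcal F)$ for every $w'$ occurring in $\mathbb T$.*

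*Proof.* Let $X'\to X$ be a Galois cover that trivializes $\mathcal F$, obtained by shrinking the level at $\ell$. By the Hochschild–Serre spectral sequence and the Eichler–Shimura relation on $X'$, it suffices to show that $R$ kills $H^i(X'_{\overline F},O/\ell^m)$ for $i<d$.

We compute on the geometric special fibre $X'_0$ of the smooth model at $w$ [RSZ]. It carries a one-dimensional $q$-divisible group $\mathcal B$ of height $n$. The operator $T_{w,i}$ is the finite flat correspondence given by the subgroups of order $q^i$ in $\mathcal B[q]$.

Let $X^{\rm no}$ be the nonordinary locus, where the formal height $h$ of $\mathcal B$ is at least $2$. It is proper. Its complement in the minimal compactification is the nonvanishing locus of the Hasse invariant, so it is affine. Apply Artin vanishing to the derived direct image of $O/\ell^m$ on the minimal compactification. This shows that $H^i(X'_0)\to H^i(X^{\rm no})$ is injective for $i<d$.

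Let $\mathfrak F$ be the endomorphism of $X_0'$ that divides $\mathcal B$ by the kernel of Frobenius. It commutes with the $T_{w,i}$. At a point of formal height $h$, counting subgroups in a lift to characteristic zero gives
$$T_{w,i}=\sum_{j+k=i}\binom hj_q\,q^{(h-j)k}\,\mathfrak F^{\,j}\,T_k^{\text{ét}},$$
where $T_k^{\text{ét}}$ sums over the étale subgroups of order $q^k$ in $\mathcal B[q]$. By the $q$-binomial theorem, at this point
$$P_w(\lambda)=\prod_{j=0}^{h-1}(\lambda-q^j\mathfrak F)\cdot\sum_k(-1)^kq^{k(k-1)/2+hk}\,T_k^{\text{ét}}\lambda^{n-h-k}.$$
The action of a finite correspondence on cohomology is determined by its multiplicities at geometric points. So $P_w(\mathfrak F)$ and $P_w(q\mathfrak F)$ both kill $H^*(X^{\rm no})$, and therefore so does $R$. ∎

The next lemma lets the Eichler–Shimura relation replace a full description of the cohomology.

**Lemma 4.2.** *Let $U$ be an irreducible representation of a group over $\overline{\mathbb Q}_\ell$, on which some element acts as a transvection. Let $U'$ be a finite-dimensional representation on which every element $g$ satisfies the characteristic polynomial of $g|_U$. Then $U'$ is a direct sum of copies of $U$.*

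*Proof.* The hypothesis passes to the Zariski closure of the group in $\mathrm{GL}(U)\times\mathrm{GL}(U')$. The projection of this closure to $\mathrm{GL}(U)$ has unipotent kernel and reductive image $\mathbb G$.

The transvections generate a connected normal subgroup $\mathbb S$ of $\mathbb G$. Decompose $U=\bigoplus U_i$ under $\mathbb S$. Each transvection acts nontrivially on only one summand, so $\mathbb S=\prod\mathbb S_i$. By the classification of irreducible groups containing a transvection [Ka, Chapter 1], each $\mathbb S_i$ is $\mathrm{SL}(U_i)$ or $\mathrm{Sp}(U_i)$. Its normalizer in $\mathrm{GL}(U_i)$ is $\mathbb G_m\mathbb S_i$.

Suppose first that $U'$ is irreducible. It is then a representation of $\mathbb G$. Its $\mathbb S$-weights are weights of $U$, so its $\mathbb S$-constituents are among the $U_i$. Hence $U'$ is induced from a representation $U_1\otimes U''$ of the stabilizer of $U_1$, where $\mathbb S$ acts trivially on $U''$.

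Let $\mu$ be an eigenvalue on $U''$ of an element $g$ of this stabilizer. Multiplying $g$ by elements of $\mathbb S_1$, we can make $g|_{U_1}$ a fixed scalar times a generic element of a maximal torus. This changes neither $\mu$ nor the action on the other $U_i$. Since $\mu$ times an eigenvalue on $U_1$ must be an eigenvalue on $U$, we get $\mu=1$. So $U''$ is trivial and $U'\cong U$.

It remains to split a self-extension of $U$ that satisfies the hypothesis. View it as a deformation of $U$ over the dual numbers. In each coset of $\mathbb S$ in $\mathbb G$, a generic element has distinct eigenvalues on $U$. Indeed, along a cycle of $k$ summands they are the $k$-th roots of the eigenvalues of a scalar times a generic element of $\mathbb S_i$, and different cycles vary independently.

For such elements the hypothesis forces the deformed eigenvalues to be constant. So the trace of the deformation is constant. Since $U$ is irreducible, the deformation is trivial. ∎

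Put $H=H^d(X_{\overline F},\mathcal L^\vee(r))$. Let $I_{\mathfrak p}$ be the inertia group at $\mathfrak p$, and let $\tau_{\mathfrak p}\in I_{\mathfrak p}$ lift a generator of tame inertia.

Consider the finitely many eigensystems consisting of $t\mapsto t(V)$ and those arising from $X$ and its boundary in the proof below. The image of $\mathbb T$ under their product is a finite $O$-module, hence closed. By Chebotarev's theorem, for each $g\in G_F$ there is therefore a monic polynomial in $\mathbb T[\lambda]$ that specializes to the characteristic polynomials of $g$ on $V$ and on all these $V_{\mathfrak a}$.

In particular, fix $g_1,\dots,g_{n^2}\in G_F$ mapping to a basis of $\mathrm{End}(V)$. There is $t_0\in\mathbb T$ with values $\det\big(\mathrm{tr}(g_ig_j)\big)$. The number $t_0(V)$ is nonzero and independent of $\mathfrak p$. If $\mathfrak a(t_0)\neq0$, then the $g_i$ form a basis of $\mathrm{End}(V_{\mathfrak a})$.

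**Proposition 4.3.** *There are $t\in\mathbb T$ with $t(V)\asymp1$ and a torsion-free $\mathbb T[G_F]$-quotient $H'$ of $H$ with the following properties.*

1. *The element $t$ kills $H^{2r}(X_{\overline F},\mathcal L^\vee(r))$ and $\ker(H\to H')$.*
2. *The module $H'\otimes\overline{\mathbb Q}_\ell$ is a direct sum of representations $V_{\mathfrak a}$ with $\mathfrak a(t_0)\ne0$, on which $\mathbb T$ acts through $\mathfrak a$. They are pure of weight $-1$ and unramified outside $\Sigma$ and $\mathfrak p$.*
3. *The group $I_{\mathfrak p}$ acts on each such $V_{\mathfrak a}$ through the group generated by a transvection, and $\mathrm{Fr}$ acts by $p^2$ on the line $(\tau_{\mathfrak p}-1)V_{\mathfrak a}$.*
4. *For $v\mid\ell$, these $V_{\mathfrak a}$ become semistable over a finite extension of $F_v$ and have Hodge–Tate weights in an interval, both independent of $\mathfrak p$.*

*Proof.* Choose $\delta\in\mathbb T$ with values $\sum_{j=0}^p\det(\tau_{\mathfrak p})^j$, and put $t_1=RR^*t_0\delta$. Since $\delta(V)=p+1$, we have $t_1(V)\asymp1$. Let $H'$ be the image of $H$ in the summand of $H\otimes E$ on which $t_1$ is invertible.

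(1) Suppose that $X$ is not compact. Its Borel–Serre boundary is a union of circle bundles over tori. Filter $\mathcal L^\vee$ by the saturated filtration defined by the unipotent radical, and use the Leray spectral sequence of these bundles.

This filters the boundary cohomology, with length bounded independently of $\mathfrak p$, by subquotients of torsion-free Hecke modules. Rationally, these modules are induced from algebraic automorphic forms on the Levi subgroup $\mathrm{Res}_{F/F^+}\mathbb G_m\times\mathrm U(n-2)$. So $\mathbb T$ acts on them semisimply, with reducible $V_{\mathfrak a}$, and $t_0$ kills them. Hence a bounded power of $t_0$ maps $H^*(X_{\overline F},\mathcal L^\vee)$ into the image of $H^*_c$.

In all cases, $\mathbb T$ acts semisimply on rational interior cohomology, which is a subquotient of $L^2$-cohomology. By Lemma 4.1 and duality, $R^{*d}$ kills $H^{2r}_c$. Also $R^d$ kills the torsion of $H$, which is a quotient of $H^{d-1}(X_{\overline F},\mathcal L^\vee(r)\otimes E/O)$. So a bounded power $t$ of $t_1$ satisfies (1).

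(3) Each $\mathfrak a$ occurring in $H'$ comes from a discrete automorphic representation $\pi'$. As $V_{\mathfrak a}$ is irreducible, the parameter of $\pi'$ is cuspidal, so $\pi'$ is tempered. Since $\mathfrak a(\delta)\neq0$, the central character of $\pi'_{\mathfrak p}$ is trivial. Thus $\pi'_{\mathfrak p}$ has a $K'$-fixed vector.

The two special vertices of this group have the same Hecke parameter. So Macdonald's spherical Plancherel formula shows that $\pi'_{\mathfrak p}$ occurs in the induction of a unitary unramified character of the minimal Levi subgroup. That subgroup is $(F_{\mathfrak p}^\times)^{r-1}$ times an anisotropic $\mathrm U(2)$. The base change of $\pi'_{\mathfrak p}$ is therefore the sum of $\mathrm{St}_2$ and unitary unramified characters; compare [LTXZZ, Appendix C]. Now (B) gives (3).

(2) The operator $R$ is invertible on $H'\otimes E$. By Lemma 4.1 and Chebotarev's theorem, each eigenspace satisfies the hypothesis of Lemma 4.2 with $U=V_{\mathfrak a}$. That lemma and (B) give (2).

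(4) The group and the level at $\ell$ do not depend on $\mathfrak p$. Tempered representations with fixed vectors at that level arise from finitely many discrete series of Levi subgroups, up to unramified twist. By (A) and (B), only finitely many inertial types occur. The Hodge–Tate weights are bounded in terms of $\mathcal L$. ∎

## 5. The special fibre at $\mathfrak p$

### 5.1. Geometric input

We work over $\breve{\mathbb Z}_p=W(\overline{\mathbb F}_p)$, with fraction field $\breve{\mathbb Q}_p$. A subscript $s$ denotes a special fibre.

**(G1) The smooth model** ([RSZ], [KR], [LZ]). The variety $Y$ has a smooth model $\mathcal Y$. It classifies polarized abelian schemes with $O_F$-action and level structure, relative to a fixed CM abelian scheme. Its supersingular locus is uniformized by the Rapoport–Zink space $\mathcal N$ of signature $(1,2r)$. The space of special quasi-homomorphisms is $(W^\sharp,\varpi(\,,))$.

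A nonzero vector $x$ defines a Cartier divisor $\mathcal Z(x)\subset\mathcal N$. Its normal bundle is the rank one part $L$ of the Lie algebra. Uniformization is compatible with special cycles.

**(G2) The supersingular strata** ([VW], [LZh]). Let $\Lambda_1\subset\Lambda_1^\vee\subset p^{-1}\Lambda_1$ be a lattice with $\dim\Lambda_1^\vee/\Lambda_1=2k+1$. The scheme $\bigcap_{x\in\Lambda_1}\mathcal Z(x)$ is a smooth projective $k$-dimensional variety $C(\Lambda_1)$. For a nonintegral lattice this intersection is empty.

The variety $C(\Lambda_1)$ classifies rank $k$ subbundles $\mathcal U$ of the trivial bundle with fibre $\Lambda_1^\vee/\Lambda_1$ such that $\mathcal U\subset\mathcal U^\perp$. Here $\mathcal U^\perp$ is the annihilator of the Frobenius twist $\mathcal U^{(p)}$. On $C(\Lambda_1)$ we have $L=\mathcal U^\perp/\mathcal U$, and the tangent bundle is $\mathcal U^\vee\otimes L$.

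For $k=r$, the rank $2r$ part of the Hodge filtration is an extension of $\mathcal U$ by $(\mathcal U^{(p)})^\vee$. By Grothendieck–Messing theory, the normal bundle in $\mathcal N_s$ is therefore $\mathcal U^{(p)}\otimes L$; compare [LTXZZ, §4.3].

**(G3) The divisor of valuation one** ([LRZ, Introduction]). The divisor $\mathcal Z(u)$ is regular. It is formally smooth outside a discrete set of *central points*, indexed by the self-dual lattices in $(W_{\mathfrak p},\varpi(\,,))$.

It has a natural regular blow-up supported at these points. This blow-up is a tame cover of the semistable almost self-dual Rapoport–Zink space, totally ramified along the exceptional divisors and étale elsewhere. By [LTXZZ, Theorems 5.2.5 and 5.3.4], its special fibre therefore has normal crossings support. Each exceptional divisor is a $\mathbb P^{n-1}$, meeting the rest of the special fibre in the Fermat hypersurface $D$ of degree $p+1$.

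Let $\mathcal X$ classify points of $\mathcal Y$ together with a special homomorphism of length $\varpi(u,u)$ and a level structure carrying that homomorphism to $u$. This is a model of $X$. The map $j:\mathcal X\to\mathcal Y$ is finite and unramified, and the supersingular locus of $\mathcal X$ is uniformized by $\mathcal Z(u)$.

Off the supersingular locus, $\mathcal X$ is smooth. Indeed, by Grothendieck–Messing theory it is smooth unless $u$ kills the Hodge line of the CM $p$-divisible group. In that case $u$ factors through a homomorphism of unit length from the conjugate CM group. This group then splits off, and the point is superspecial.

Thus $\mathcal X$ is regular, and it is smooth outside the central points.

### 5.2. Chern numbers

**Lemma 5.1.** *On $C(\Lambda_1)$ of dimension $k$, with $l=c_1(L)$, we have*
$$\int l^k=\prod_{i=1}^k(1-p^{2i}),\qquad\int c_k(\mathcal U^{(p)})=b_k,\qquad\int c_k(\mathcal U^{(p)}\otimes L)=e_k .$$

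The first and third numbers also appear in [LZ] and [XZ].

*Proof.* Let $c(\lambda)$ be the Chern polynomial of $\mathcal U$. The filtration by $\mathcal U\subset\mathcal U^\perp$ gives $c(\lambda)(1+l\lambda)c(-p\lambda)=1$. Hence $c(\lambda)(1+l\lambda)=(1-pl\lambda)c(p^2\lambda)$. Comparing coefficients gives
$$c_i(\mathcal U)=a_i\,l^i\Big/\prod_{m=1}^i(p^{2m}-1).$$
A nonisotropic rational vector defines a section of $\mathcal U^\vee$. Its zeros are simple, and they are the $a_k$ maximal isotropic subspaces of the orthogonal complement of that vector. So $\int c_k(\mathcal U)=(-1)^ka_k$. The three formulas follow, using $c_k(\mathcal U^{(p)}\otimes L)=\sum_ip^ic_i(\mathcal U)l^{k-i}$. ∎

### 5.3. Two classes attached to one cycle

For $h\in S$, let $C_h$ be the $r$-dimensional variety $C(h_{\mathfrak p}\Lambda^\sharp_{\mathfrak p})\subset\mathcal Z(u)$. Uniformization gives a finite unramified map $\iota:B=\coprod_hC_h\to\mathcal X_s$, and $H^0(B,\mathcal L)=M$.

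Put $N=H_c^{2r}(\mathcal X_s,\mathcal L(r))$. We define three maps.

- The map $\Delta:M\to N$ takes the cycle class in the regular scheme $\mathcal X$, where $B$ has codimension $r$, and restricts it to $\mathcal X_s$.
- The map $\mathcal E:M\to N$ starts from the fundamental class of $B$ in $\mathcal Y_s$, where $B$ also has codimension $r$. This class lies in $H^{2r}(B,\iota^!j^!O(r))$. Apply the natural transformation $j^!\to j^*$, multiply by the given section of $\mathcal L$, and push forward along $\iota$.
- The map $\nabla:N\to M$ restricts to $B$ and takes the trace.

The transformation $j^!\to j^*$ exists because $j$ is unramified. The diagonal makes the identity functor a summand of $j^*j_!$, and one applies $j^*$ to $j_!j^!\to\mathrm{id}$. Where $j$ is a closed immersion, this is the map that forgets supports.

These constructions commute with étale changes of level of $\mathcal X$ and $\mathcal Y$. So all three maps are $\mathbb T$-linear, with integral coefficients.

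**Lemma 5.2.** *We have $\nabla\Delta=\mathcal T[b]$ and $\nabla\mathcal E=\mathcal T[e]$ on $M$.*

*Proof.* By uniformization, the components of $C_h\times_{\mathcal X}B$ correspond to the lattices $\Lambda'$ of §2. By (G2), the component with invariant $k$ is the $k$-dimensional stratum attached to the sum of the two lattices.

On this stratum, the tautological bundle of either $r$-dimensional variety is an extension of $\mathcal U$ by a trivial bundle. So the excess bundle in $\mathcal Y_s$ has class $\mathcal U^{(p)}\otimes L$.

The normal bundle of $\mathcal Y_s$ in $\mathcal Y$ is trivial, and that of $\mathcal X$ is $L$. So the excess bundle in $\mathcal X$ has class $\mathcal U^{(p)}\otimes L+1-L$. Its $k$-th Chern class is $c_k(\mathcal U^{(p)})$. Now apply the excess intersection formula and Lemma 5.1. ∎

**Proposition 5.3.** *In $N\otimes E$ we have $\mathcal Ef'=(\eta/\beta)\,\Delta f'$.*

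*Proof.* Let $M_{\mathfrak f}$ and $N_{\mathfrak f}$ be the generalized $\mathfrak f$-eigenspaces in $M\otimes E$ and $N\otimes E$. On $M_{\mathfrak f}$ we have $\nabla\Delta=\beta\neq0$ and $\nabla\mathcal E=\eta$. It suffices to prove $\dim N_{\mathfrak f}\leq\dim M_{\mathfrak f}$, since $\nabla$ is then injective on $N_{\mathfrak f}$.

Consider the vanishing cycle sequence
$$\bigoplus_{x\ \rm central}(R^d\Phi\,\mathcal L(r))_x\longrightarrow N\longrightarrow H^{2r}_c(X_{\overline F},\mathcal L(r)).$$
When $X$ is not compact, nearby cycles still compute the last group by [LS], because $\mathcal X$ is a normalization over a Siegel moduli scheme. That group is killed by $R^{*d}$, so it has no rational $\mathfrak f$-part.

The first map factors through the inertia coinvariants. At $x$, these are, up to twist, the $H^{2r}$ of the generic fibre of the strict localization of $\mathcal X$. We compute this on the blow-up in (G3). By purity, and since $\mathbb P^{n-1}\smallsetminus D$ is affine, it is rationally the stalk of $\mathcal L$ tensored with a twist of
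$$\Omega=H^{n-1}(\mathbb P^{n-1}\smallsetminus D,E).$$
So $N_{\mathfrak f}$ is a quotient of the $\mathfrak f$-part of a space of automorphic forms on $J$. This space is defined like $M\otimes E$, except that at $\mathfrak p$ its forms transform by $\Omega$ under a hyperspecial subgroup.

Let $\mathsf B$ be a Borel subgroup of the finite unitary group. We claim that $\dim\Omega^{\mathsf B}=1$. Write the equation of $D$ as $x_1x_n^p+x_nx_1^p+\cdots$. In the complement of $D$:

- The part $x_n\neq0$, modulo the centre of the unipotent radical, is $\mathbb A^{n-2}\times\mathbb G_m$. The group $\mathsf B$ acts trivially on its cohomology.
- The part $x_n=0$ is an affine line bundle over the analogous variety for $n-2$.

By induction, the $\mathsf B$-invariant cohomology of $\mathbb P^{n-1}\smallsetminus D$ has Euler characteristic zero. Its only nonzero rational cohomology groups are $H^0$ and $\Omega$, so the claim follows.

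The local packet of $\pi_{\mathfrak p}$ consists of the constituents of one unitary unramified principal series. By the claim and the Iwasawa decomposition, its vectors transforming by $\Omega$ have total dimension one. The same is true of its spherical vectors. By (A), the two $\mathfrak f$-parts therefore have the same dimension. ∎

### 5.4. The reciprocity law

For $z\in H^{2r}(\mathcal X,\mathcal L^\vee(r))$, put $z\cdot f'=\sum_h\int_{C_h}\langle z,f'\rangle$.

**Proposition 5.4.** *There is a class $z\in H^{2r}(X,\mathcal L^\vee(r))$, supported in codimension $r$, whose restriction to $X_{\breve{\mathbb Q}_p}$ extends to a class on $\mathcal X$ with $z\cdot f'\asymp1$.*

*Proof.* Take $T$ and $\phi'$ from Proposition 3.2. Consider the Kudla–Rapoport cycle on $\mathcal Y$ classifying $r$-tuples $x$ of special homomorphisms with Gram matrix $\varpi T$ and level condition $\phi'$. It is open and closed in a fibre product of $r$ special divisors. Give it the corresponding component of the product of the divisor classes.

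Evaluation at $x$ is a section on this cycle of the dual of the local system of polynomials on $(\Lambda_\ell^\sharp)^r$. Multiply by this section and push forward to $\mathcal Y$. Then pull back to $\mathcal X$, and restrict to the polynomials that factor through $\mathrm{pr}_W$. This defines $z$.

On the generic fibre of $\mathcal Y$ the divisors meet transversally, in Kudla's special cycle, which is defined over $F$. Its preimage in $X$ has components of codimension $r$ or $r-1$. On the latter, the pulled back class is multiplied by the first Chern class of the normal bundle of $X\to Y$. So $z$ is supported in codimension $r$.

By uniformization, the local contribution of a tuple $x$ to $z\cdot f'$ is the degree of $\prod_ic_1(\mathcal O(\mathcal Z(x_i)))$ on $C_h$. Apply (G1) and (G2) to each $x_i$ in turn. If $x_i$ lies in the current lattice, it contributes $c_1(L)$. If not, it cuts out the stratum of the enlarged lattice, which is a divisor or empty. By Lemma 5.1, the degree is $\Phi(h_{\mathfrak p}^{-1}x)$, as in [LZ, §6]. Therefore
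$$z\cdot f'=\mathsf a_{f'}(T,\Phi\otimes\phi')\asymp1.\qquad∎$$

## 6. Ramified Galois cohomology classes

Fix a $G_F$-stable $O$-lattice $V_O\subset V$.

**Proposition 6.1.** *There are classes $\kappa_{\mathfrak p}\in H^1(F,V_O/\beta)$ with the following properties.*

1. *The class $\kappa_{\mathfrak p}$ is unramified outside $\Sigma$ and $\mathfrak p$.*
2. *For $v\mid\ell$, the extension defined by $\kappa_{\mathfrak p}$ is a quotient of a lattice in a representation that is semistable over a fixed finite extension of $F_v$, with Hodge–Tate weights in a fixed interval.*
3. *For some $m_0$ independent of $\mathfrak p$, the element $\kappa_{\mathfrak p}(\tau_{\mathfrak p})$ is nonzero modulo $\ell^{m_0}$.*

*Proof. Step 1: a linking pairing.* Put $\mathcal H=H^{2r}(X_{\breve{\mathbb Q}_p},\mathcal L^\vee(r))$. Let $\mathcal K$ be the direct image with proper supports of $\mathcal L(r)$ on $\mathrm{Spec}\,\breve{\mathbb Z}_p$. Represent the localization triangle
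$$R\Gamma_s(\mathcal K)\to R\Gamma(\breve{\mathbb Z}_p,\mathcal K)\to R\Gamma(\breve{\mathbb Q}_p,\mathcal K)$$
by a short exact sequence of complexes of free $O$-modules. The middle term has $H^{2r}=N$. The cycle $f'$ defines a class $[f']\in H_s^{2r}(\mathcal K)$ with image $\Delta f'$.

By Proposition 5.3, $\mathcal Ef'-(\eta/\beta)[f']$ is the coboundary of a cochain with coefficients in $E$. Restrict this cochain to the generic point and reduce it modulo $O$. We obtain a class
$$y\in H^{2r-1}(\breve{\mathbb Q}_p,\mathcal K\otimes E/O).$$
Its Bockstein is the restriction of $\mathcal Ef'$. Its boundary in $H_s^{2r}(\mathcal K\otimes E/O)$ is $-(\eta/\beta)[f']$.

For a torsion class $x\in\mathcal H$, cup product and trace define
$$\mathrm{lk}(x)=x\cup y\in H^1(\breve{\mathbb Q}_p,E/O(1))=E/O .$$
This depends only on the Bockstein of $y$, since torsion classes pair trivially with divisible ones. That Bockstein is an integral $\mathfrak f$-eigenvector, so
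$$\mathrm{lk}(t'x)=t'(V)\,\mathrm{lk}(x)\qquad(t'\in\mathbb T).\tag{3}$$
If $x$ extends to $\mathcal X$, the compatibility of cup products with boundary maps gives
$$\mathrm{lk}(x)=\pm(\eta/\beta)\,(x\cdot f')\bmod O.\tag{4}$$

*Step 2: extension to all of $\mathcal H$.* There is an exact sequence
$$0\to H_{I_{\mathfrak p}}(-1)\to\mathcal H\to H^{2r}(X_{\overline F},\mathcal L^\vee(r)).$$
Let $P\in\mathbb T[\lambda]$ specialize to the characteristic polynomials of $\mathrm{Fr}$ on $V(-1)$ and on the $V_{\mathfrak a}(-1)$. Write $P(\lambda)=(\lambda-1)Q(\lambda)+P(1)$.

By Proposition 4.3(3), $P(1)$ kills $H'$, and $Q(\mathrm{Fr})$ kills $H'_{I_{\mathfrak p}}(-1)\otimes E$. So $t^2Q(\mathrm{Fr})\mathcal H$ is torsion, and we may define
$$\Psi:\mathcal H\to E/O,\qquad\Psi(x)=\mathrm{lk}\big(t^2Q(\mathrm{Fr})x\big).$$
This functional satisfies (3). Use $\tau_{\mathfrak p}$ to trivialize the Tate twist. Since $t$ kills $\ker(H\to H')$, the functional $\Psi$ induces one on $H'$, which factors through $H'_{I_{\mathfrak p}}$. The induced functional is killed by
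$$P(1)(V)=p^{-r}\prod_i(y_0-y_i)=\pm p^{-r^2-r}\beta .$$

We have $Q(1)(V)\asymp1$, because $1$ is a simple eigenvalue of $\gamma^2$ on $V(-1)$. The class $z$ is defined over $F$, so it is fixed by $\mathrm{Fr}$. Hence (4) gives
$$\Psi(tz)=\pm\beta^{-1}\cdot t(V)^3\,Q(1)(V)\,\eta\,(z\cdot f')\bmod O.\tag{5}$$
By (2) and Proposition 5.4, the factor after $\beta^{-1}$ is $\asymp1$.

*Step 3: Galois equivariant maps.* Let $g\in O[G_F]$. By Cramer's rule, there are $r_i\in\mathbb T$ such that $t_0g=\sum r_ig_i$ on $V$ and on all $V_{\mathfrak a}$ occurring in $H'$. By Proposition 4.3(2), this identity holds on $H'$. If $g$ kills $V$, then all $r_i(V)$ vanish, so $t_0(V)\Psi(gH')=0$.

Fix $m_1$ such that the image of $O[G_F]$ contains $\ell^{m_1}\mathrm{End}(V_O)$. Fix a basis $v_i$ of $V_O$, with dual basis $v_i^*$. The formula
$$\langle\Psi_i(x),\mu\rangle=t_0(V)\,\Psi\big((\ell^{m_1}v_i\otimes\mu)\,x\big)\qquad(x\in H',\ \mu\in V_O^\vee)$$
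is then well defined. It gives $G_F$-equivariant maps
$$\Psi_i:H'\to\beta^{-1}V_O/V_O\cong V_O/\beta,\qquad\sum_i\langle\Psi_i(x),v_i^*\rangle=\ell^{m_1}t_0(V)\Psi(x).\tag{6}$$

*Step 4: the classes.* The class $tz$ is geometrically trivial, so it has an Abel–Jacobi image $\kappa\in H^1(F,H')$. The element $\kappa(\tau_{\mathfrak p})\in H'_{I_{\mathfrak p}}$ is the image of $tz\in H_{I_{\mathfrak p}}(-1)$. By (5) and (6), one of the classes $\Psi_i(\kappa)$ has property 3. Call it $\kappa_{\mathfrak p}$.

At a place outside $\Sigma$ and $\mathfrak p$, the restriction of $\kappa$ to inertia is a Frobenius-fixed element of $H'(-1)$. It vanishes by purity. This proves property 1.

Finally, $tz$ is supported on a closed subset $Z$ of codimension $r$. So the extension defined by $\kappa$ is rationally obtained, by pullback and pushout, from $H^d((X\smallsetminus Z)_{\overline F},\mathcal L^\vee(r))$. This representation is de Rham. Indeed, over a finite extension of $F$, the local system $\mathcal L^\vee\otimes E$ is a summand of a sum of twists of relative cohomology sheaves of abelian schemes.

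A de Rham extension of semistable representations is semistable [Be]. So Proposition 4.3(4) applies to the extension defined by $\kappa$. Its pushout along $\Psi_i$ is a quotient of its direct sum with $V_O$. This proves property 2. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.1.** Suppose that $0\neq s^+\in H^1_f(F^+,V^+)$. Choose $V_1$ and $\gamma$ as in Proposition 3.1. Let $\Gamma$ be the kernel of $\mathrm{Ind}V\oplus\mathrm{Ind}V_1\oplus\varepsilon$.

The Lie algebra of $G_{F^+}/\Gamma$ is reductive. It acts semisimply on $V^+$, and without invariants since the weight is $-1$. Hence $H^1(G_{F^+}/\Gamma,V^+)=0$. So $s^+|_\Gamma$ is a nonzero equivariant homomorphism, and its image spans $V^+$.

After multiplying $\gamma$ by an element of $\Gamma$, we may assume that $s^+(\gamma)\notin(\gamma-1)V^+$. This preserves (H) and (1). By Shapiro's lemma, $s^+$ corresponds to a class $s\in H^1_f(F,V^\vee(1))$ with
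$$s(\gamma^2)\notin(\gamma^2-1)V^\vee(1).\tag{7}$$
By purity, $H^1(F_v,V_O^\vee(1))$ is finite for $v\nmid\ell$. So we may scale $s$ to be integral, unramified outside $\Sigma$, and locally trivial above $\Sigma\smallsetminus\{\ell\}$.

Take the sequence of primes $\mathfrak p$ attached to this $\gamma$. Global reciprocity and Proposition 6.1(1) give
$$\langle s,\kappa_{\mathfrak p}\rangle_{\mathfrak p}+\sum_{v\mid\ell}\langle s,\kappa_{\mathfrak p}\rangle_v=0\quad\text{in }O/\beta.\tag{8}$$
Recall that $\beta\to0$. By compactness, pass to a subsequence along which the localizations of $\kappa_{\mathfrak p}$ at each $v\mid\ell$ converge to some $\kappa_v\in H^1(F_v,V_O)$. We may also assume that the restrictions of $\kappa_{\mathfrak p}$ to $I_{\mathfrak p}$ converge to some $x\in V_O(-1)$.

Tong Liu [TL] proved that a lattice is semistable if each of its finite quotients is a quotient of a semistable lattice with Hodge–Tate weights in a fixed interval. By Proposition 6.1(2), it follows that $\kappa_v\in H^1_g(F_v,V)$. This group equals $H^1_f(F_v,V)$ by purity. Hence $\langle s,\kappa_v\rangle_v=0$.

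The first term of (8) is, up to sign, the natural pairing of $s(\mathrm{Fr})$ with $\kappa_{\mathfrak p}|_{I_{\mathfrak p}}$. Passing to the limit gives $\langle s(\gamma^2),x\rangle=0$.

By Proposition 6.1(3), $x\neq0$. It is fixed by $\gamma^2$, so it spans the line $V(-1)^{\gamma^2}$. This line is dual to the $\gamma^2$-coinvariants of $V^\vee(1)$. That contradicts (7). ∎

**Proof of Corollary 1.2.** Let $\rho:G_{F^+}\to\mathrm{GL}_2(\mathbb Q_\ell)$ be the representation of the curve or newform, normalized to have determinant $\varepsilon$. In the absence of complex multiplication, its image is open for every $\ell$.

Put $V_0=\mathrm{Sym}^{2r-1}\rho\otimes\varepsilon^{1-r}$. Then $V=V_0|_{G_F}\otimes\chi$ is irreducible. By [NT] and quadratic base change, it comes from a balanced $\Pi$.

Choose a basis in which $\rho(c)=\mathrm{diag}(1,-1)$. Choose $\xi\in\mathbb Z_\ell^\times$ of infinite order and close to $-1$. By openness, there are $\gamma_\pm\in c\cdot\ker\chi$ with
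$$\rho(\gamma_+)=\mathrm{diag}(1,\xi),\qquad\rho(\gamma_-)=\mathrm{diag}(-\xi,-1).$$
The eigenvalues of $\gamma_\pm$ on $V_0$ are $\pm\xi^i$ for $1-r\leq i\leq r$. Also $\chi(\gamma_\pm^2)=1$. So $1$ is a simple eigenvalue of $\gamma_\pm^2$ on $V$.

If $\mathrm{Ind}V$ is irreducible, this proves (H). Otherwise $\chi$ extends to $G_{F^+}$, and the two constituents are the twists of $V_0$ by its two extensions. Then $\gamma_+$ satisfies (H) for one constituent and $\gamma_-$ for the other. ∎

**Proof of Corollary 1.3.** By (B), the restriction of $V$ to $G_{F_v}$ is indecomposable, so the semisimple representation $V$ is irreducible. Let $\gamma$ be a Frobenius lift at the place of $F^+$ below $v$. The eigenvalues of $\gamma^2$ on $V$ are $\varepsilon(\gamma)^{2i}$ for $1-r\leq i\leq r$. So (H) holds. ∎
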